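\documentclass[reqno,11pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks
\def\R{\mathbb R}
\def\eps{\varepsilon}
\def\div{\operatorname{div}}
\def\Re{\operatorname{Re}}
\def\dist{\operatorname{dist}}
\def\ls{\lesssim}
\def\lss{\lesssim_*}
\def\K{\mathcal K}
\def\I{\mathcal I}
\def\Y{\mathcal Y}
\def\X{\mathcal X}
\def\V{\mathcal V}
\def\n{\mathbf n}

\begin{document}
\title[Blow-up for the parabolic-hyperbolic liquid crystal model]{On finite time blow-up for Ericksen-Leslie's parabolic-hyperbolic liquid crystal model in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

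\begin{abstract}
We prove that smooth finite energy solutions of Ericksen-Leslie's parabolic-hyperbolic liquid crystal model on $\R^3$ can blow up in finite time. The model is the incompressible Navier-Stokes equations coupled with a wave map into $\mathbb S^2$, without external forces. The initial data belong to every Sobolev space, and their energy can be arbitrarily small. The director stays on a great circle, so neither the topology nor the curvature of the sphere is involved. Both the velocity gradient and the director gradient become unbounded. Among data with a planar director, those which blow up before any prescribed time are dense in the energy topology, and with up to one more derivative, the endpoint excluded. The proof iterates one step: a train of director waves drives a flow, which raises the frequency of a tiny wave and focuses it into a new train at a much smaller scale.
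\end{abstract}
\maketitle

\section{Introduction}

In the theory of Ericksen \cite{Er} and Leslie \cite{Le}, a nematic liquid crystal is described by a velocity $u$ and a unit director $d$. We take the one-constant elastic energy and keep only the Newtonian part of the viscous stress. With $D_t=\partial_t+u\cdot\nabla$, the equations on $\R^3$ are
\begin{equation}\label{EL}
\left\{\begin{array}{c}
\partial_tu+u\cdot\nabla u+\nabla\pi=\frac12\mu_4\Delta u-\div(\nabla d\odot\nabla d),\qquad \div u=0,\\[2pt]
\rho_1D_t^2d=\Delta d+(|\nabla d|^2-\rho_1|D_td|^2)d,\qquad d\in\mathbb S^2 .
\end{array}\right.
\end{equation}
Here $\mu_4>0$ is the viscosity and $\rho_1>0$ is the inertial constant. Jiang and Luo \cite{JL} proved that \eqref{EL} has a unique local classical solution for data of any size. This paper concerns the question whether that solution is always global.

\subsection{$\rho_1=0$, parabolic model}
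If inertia is replaced by friction, the director solves a transported harmonic map heat flow. In two dimensions there are global weak solutions with finitely many singular times \cite{LLW}, and singularities do occur \cite{LLWWZ}. Three-dimensional examples were given by Huang, Lin, Liu and Wang \cite{HLLW}. These constructions use the geometry of $\mathbb S^2$.

\subsection{$\rho_1>0$, parabolic-hyperbolic model}
Jiang and Luo \cite{JL,JL2} also treated the Leslie stress, and obtained small global solutions when the director is damped. Without damping, small localized data give global solutions in $\R^3$ by Cai and Wang \cite{CW}; see also Huang, Jiang, Luo and Zhao \cite{HJLZ}. For planar directors in $\R^2$ the same was proved by Wang \cite{Wa}, after the almost global result \cite{HJZ}.

For large data, singularities are known in reductions to fewer variables. Chen, Huang and Liu \cite{CHL} and Chen and Sofiani \cite{CS} found cusps in one-dimensional Poiseuille flows with unequal elastic constants. Chen, Huang and Xu \cite{CHX} proved singularity formation for axisymmetric Poiseuille flows, where singularities carry a harmonic map \cite{CHXZ}. The equivariant wave maps on $\R^{1+2}$ which blow up \cite{KST,RS} also solve \eqref{EL}, with $u=0$. All these solutions are invariant under translations in some direction, so they have infinite energy on $\R^3$. To our knowledge, no singular solution of \eqref{EL} on $\R^3$ with smooth finite energy data was known.

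\subsection{Main results}
Rescaling allows any positive constants in what follows, so we write the equations for $\rho_1=1$ and $\mu_4=2$. For a planar director $d=(\cos\theta,\sin\theta,0)$, system \eqref{EL} becomes
\begin{equation}\label{E}
\begin{gathered}
\partial_tu+u\cdot\nabla u-\Delta u+\nabla\pi=-\div(\nabla\theta\otimes\nabla\theta),\qquad\div u=0,\\
D_t\theta=w,\qquad D_tw=\Delta\theta .
\end{gathered}
\end{equation}
The rescaling acts on $t$, $x$, $u$ and $\theta$ in this planar system. We write $U=(u,\theta,w)$ and $H^\infty=\bigcap_sH^s(\R^3)$.

\begin{theorem}\label{main}
Let $U^{in}=(u^{in},\theta^{in},w^{in})\in H^\infty$ with $\div u^{in}=0$. Let $0\le\sigma<1$ and $\epsilon_0>0$. Then there are $T\in(0,\epsilon_0)$ and a solution $U\in C([0,T);H^\infty)$ of \eqref{E} such that
\[
\|u(0)-u^{in}\|_{H^\sigma}+\|\theta(0)-\theta^{in}\|_{H^{\sigma+1}}+\|w(0)-w^{in}\|_{H^\sigma}<\epsilon_0,
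\]
and the corresponding solution $(u,d)$ of \eqref{EL} satisfies
\[
\int_0^T\|\nabla u\|_{L^\infty}\,dt=\infty,\qquad\int_0^T\|\nabla d\|^2_{L^\infty}\,dt=\infty .
\]
\end{theorem}

Taking $U^{in}=0$ gives blow-up from data of arbitrarily small energy. The director equation in \eqref{E} is linear once $u$ is given, so the singularity is produced by the coupling. The theorem makes no claim about the Navier-Stokes equations alone, about two dimensions, or about the full Leslie stress.

At small scales the fluid responds to director waves as a Stokes flow. We arrange a long and weak wave train, the \emph{pump}, so that it drives a straining flow whose centre travels at the wave speed. A second wave, the \emph{seed}, travels with that centre. Its frequency grows exponentially in the length of the pump. Small extra pulses in the pump correct the aberrations of the seed's front to high order. The seed then focuses, and at its focus it is a new pump. Because the gain is exponential, the initial seed can be small in a high Sobolev norm.

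Several ideas come from elsewhere. Blow-up through layers, each amplifying the next, is the strategy of C\'ordoba and Mart\'inez-Zoroa \cite{CMZ}. It was carried out for the unforced Euler equations in \cite{OA,ABC}; compare also Tao's self-replicating cascade \cite{Tao}. The amplification used here is the frequency shift at an acoustic horizon \cite{Un}. The pump resembles a focus wave mode \cite{Br}, and it accumulates strain over many scales as in \cite{KS}. The seed is computed by the geometric optics of short pulses \cite{AR}.

Section 2 contains the energy estimates. Section 3 constructs the pump. Section 4 shows that an amplifying solution turns a small seed into a pump. Section 5 shows that the pump produces a new amplifying solution. Theorem \ref{main} is proved in Section 6.

\section{Energy estimates}

We write $f=(\nabla\theta,w)$ and $\|\cdot\|_q=\|\cdot\|_{L^q(\R^3)}$. The matrix $\nabla u$ is measured in the operator norm. All velocities are divergence free, and $P_{\le n}$ is a smooth frequency cutoff. Data in $H^\infty$ give a unique local $H^\infty$ solution of \eqref{E}, by \cite[Theorem 1.1(II)]{JL}. The usual energy method shows that it depends continuously on the data, and that $\|(u,f)\|_2$ does not increase.

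\subsection{Scaling and differences}
The \emph{frame of scale $\lambda$} at $(T,X)$ with velocity $u_*$ is given by
\[
t=T+\lambda t',\quad x=X+\lambda(x'+u_*t'),\quad u=u_*+u',\quad\theta=\lambda^{1/2}\theta',\quad w=\lambda^{-1/2}w'.
\]
In this frame \eqref{E} keeps its form, except that $\partial_tu+u\cdot\nabla u$ is multiplied by $\lambda$. The original variables correspond to $\lambda=1$. In the frame of scale $\lambda$ we set
\[
|h|_\sigma=\|(\lambda^2-\Delta)^{\sigma/2}h\|_2,\qquad[h]=\|h\|_\infty+\||D|^{2/3}h\|_{9/2}.
\]
The Kato-Ponce product rule, interpolation, duality and Sobolev embedding give
\begin{equation}\label{prod}
|h\varphi|_\sigma\ls[h]|\varphi|_\sigma\quad(|\sigma|\le\tfrac23),\qquad|h|_{-1/3}\ls\|h\|_{18/11},\qquad|h|_{-4/3}\ls\|h\|_{18/17}.
\end{equation}
For two triples on a time interval $I$, put
\[
\dist_I(U,\tilde U)=\int_I\|\nabla(u-\tilde u)\|_\infty\,dt+\Big(\int_I[f-\tilde f]^2+\lambda[u-\tilde u]^2\,dt\Big)^{1/2}.
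\]
This does not depend on the frame.

The difference $D=(v,\phi,\psi)$ of two approximate solutions $U$ and $\tilde U$ satisfies
\begin{equation}\label{L}
\begin{aligned}
&\partial_t\phi+u\cdot\nabla\phi+v\cdot\nabla\tilde\theta=\psi+F_1,\qquad
\partial_t\psi+u\cdot\nabla\psi+\div(\tilde wv)=\Delta\phi+F_2,\\
&\lambda\partial_tv-\Delta v+\nabla\pi=-\div\Sigma+F_3,\qquad
\Sigma=\nabla\theta\otimes\nabla\phi+\nabla\phi\otimes\nabla\tilde\theta+\lambda u\otimes v+\lambda v\otimes\tilde u,
\end{aligned}
\end{equation}
where $F$ is the difference of the residuals. We measure $D$ by
\[
Y^2=|\phi|_{2/3}^2+|\psi|_{-1/3}^2+\lambda|v|_{-1/3}^2 .
\]
The value of $Y$ in the original variables is $\lambda^{4/3}$ times its value in the frame of scale $\lambda$.

Transport by $u$ preserves $|\cdot|_0$ and increases $|\cdot|_{\pm1}$ at a rate at most $\|\nabla u\|_\infty$. By interpolation the rate for $|\cdot|_\sigma$ is at most $|\sigma|\|\nabla u\|_\infty$ when $|\sigma|\le1$. Hence
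\begin{equation}\label{en}
\begin{aligned}
\tfrac12\tfrac{d}{dt}Y^2+|v|_{2/3}^2\le{}&(\tfrac23\|\nabla u\|_\infty+2\lambda)Y^2+(|\Sigma|_{-1/3}+|F_3|_{-4/3})|v|_{2/3}\\
&+(|v\cdot\nabla\tilde\theta|_{2/3}+|\tilde wv|_{2/3}+|F_1|_{2/3}+|F_2|_{-1/3})Y .
\end{aligned}
\end{equation}

\begin{definition}
Let $\nu>0$ be nondecreasing. A triple $U_*$ is \emph{$(B,\varrho,\nu)$-stable} on an interval if the following holds on every subinterval $I=[t',t'']$. Whenever $U$ and $\tilde U$ are within $\dist_I\le\varrho$ of $U_*$, every solution of \eqref{L} satisfies
\begin{equation}\label{stab}
\sup_I\frac Y\nu+\Big\|\frac{|v|_{2/3}}\nu\Big\|_{L^2(I)}\le B\Big(\frac{Y(t')}{\nu(t')}+\Big\|\frac{|F_1|_{2/3}+|F_2|_{-1/3}}\nu\Big\|_{L^1(I)}+\Big\|\frac{|F_3|_{-4/3}}\nu\Big\|_{L^2(I)}\Big).
\end{equation}
\end{definition}
This notion is also independent of the frame.

\subsection{Growth of frequency}
The next lemma says that frequency grows no faster than the strain allows. The coefficient $1+1/m$ is essential below.

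\begin{lemma}\label{growth}
Let $U$ solve \eqref{E} on $[0,t]$, $t\le1$, and let $(u,f)=(u^1,f^1)+(u^2,f^2)$. Assume that $(u^1,f^1)$ has frequencies $|\xi|\le n_0$, and that $(u,f)$ and $(u^1,f^1)$ have $L^2$ norms at most $n_0$, where $n_0\ge2$. Then, for $m\ge3$, the quantity $N_m=\|\nabla^m(u,f)\|_2^{1/m}$ satisfies
\[
N_m(t)\le C_m\big(N_m(0)+n_0^{10}\big)\exp\int_0^t\Big((1+\tfrac1m)\|\nabla u^1\|_\infty+\tfrac Cm\|f^1\|_\infty^2+C_m\|\nabla u^2\|_\infty+C_m\|f^2\|_\infty^2\Big).
\]
\end{lemma}

\begin{proof}
Apply $\nabla^m$ to the equations for $u$, $\nabla\theta$ and $w$, and take the $L^2$ energy identity. Let $n=N_m+C_mn_0^{10}$ and $\mathcal D=\|\nabla^{m+1}u\|_2$. The dissipation is $\mathcal D^2$. Expand each quadratic term according to the splitting.

If both factors have index 2, the Gagliardo-Nirenberg inequalities bound the contribution by $C_m(\|\nabla u^2\|_\infty n^{2m}+\|f^2\|_\infty n^m\mathcal D)$.

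Suppose one factor has index 1. The terms with exactly one derivative on $u^1$ are $m$ terms from the transport commutator and at most one stretching term. Each is bounded by $\|\nabla u^1\|_\infty n^{2m}$. The terms with no derivative on $f^1$ have coefficients independent of $m$, and contribute at most $C\|f^1\|_\infty n^m\mathcal D$. In every other term, $i\ge1$ further derivatives fall on the factor with index 1. For these use
\[
\begin{gathered}
\|\nabla^i(u^1,f^1)\|_\infty\ls n_0^{i+3},\qquad\|\nabla^{m-i}(u,f)\|_2\le n_0n^{m-i},\\
\|\nabla^{m+1-i}u\|_2\le n_0^{-5i}\mathcal D+n_0^{5(m+1-i)+1}.
\end{gathered}
\]
Together with the products of two factors with index 1, they contribute at most $\frac14\mathcal D^2+C_mn^{2m}$. Absorb $\mathcal D$ and apply Gronwall's inequality.
\end{proof}

With $(u^1,f^1)=0$, the lemma shows that a solution continues as long as $\int(\|\nabla u\|_\infty+\|f\|_\infty^2)\,dt$ is finite.

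\subsection{A Strichartz estimate}

\begin{lemma}\label{str}
Let $D_t\phi=\psi+F_1$ and $D_t\psi=\Delta\phi+F_2$ on $I$. Suppose that $\ell\ge1$, $|I|\le\ell$ and $\ell\int_I\|\nabla u\|_\infty\,dt\le1$. Then for $n\ge1$
\[
\|P_{\le n}(\nabla\phi,\psi)\|_{L^4(I\times\R^3)}\ls n^3\big(\|(\nabla\phi,\psi)\|_{L^\infty H^{-1}}+\|(\nabla F_1,F_2)\|_{L^1H^{-1}}\big).
\]
\end{lemma}

\begin{proof}
Put $Z=P_{\le n}(\psi+i|D|\phi)$ and $F=(D_t-i|D|)Z$. By the commutator estimates of Friedrichs and Calder\'on for Lipschitz fields, $\|Z\|_{L^\infty L^2}+\|F\|_{L^1L^2}$ is at most $Cn$ times the bracket in the statement.

Let $X(t,y)$ be the flow of $u$. Take a nonzero Schwartz function $\chi$ with frequencies in the unit ball, and set $\chi_y=\chi((x-X(t,y))/\ell)$. Then
\[
(\partial_t+u(t,X)\cdot\nabla-i|D|)(\chi_yZ)=\chi_yF+\chi_y(u(t,X)-u)\cdot\nabla Z-i[|D|,\chi_y]Z .
\]
The $L^2_x$ norm of the right side is $\ls\|F\|_2+(\ell n\|\nabla u\|_\infty+\ell^{-1})\|Z\|_2$. This holds both uniformly in $y$ and in $L^2(\ell^{-3}dy)$, because the flow preserves volume. A time-dependent translation removes $u(t,X)\cdot\nabla$. Apply Strichartz's inequality $\|e^{it|D|}h\|_{L^4(\R^{1+3})}\ls\|h\|_{\dot H^{1/2}}$ to $\chi_yZ$, and integrate its fourth power against $\ell^{-3}dy$.
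\end{proof}

\subsection{Wave fronts}\label{fronts}
The rays of a field $u$ solve $\dot x=u+\xi/|\xi|$, $\dot\xi=-(\nabla u)^\top\xi$. The rays through $(T,X)$ form its backward cone. The \emph{ray $\omega$} is the one with $\xi(T)=\omega\in\mathbb S^2$. When discussing it we rotate coordinates so that $\omega=e_1$, and write $x=(x_1,y)$ and $u=(u_1,u_\perp)$.

Where the cone is a graph $x_1=h(t,y)$ near this ray, it satisfies
\begin{equation}\label{front}
\partial_th=|\n|+u\cdot\n,\qquad\n=(1,-\nabla h),
\end{equation}
with $u$ evaluated on the graph. Put $V=u_\perp-\nabla h/|\n|$ and $S=\partial_1u\cdot\n$. The lateral position $y(t)$ of the ray, its lateral deformation $G(t)$ and its frequency $\nu_\omega(t)$ satisfy
\[
\dot y=V,\qquad\dot G=(\nabla_yV)G,\qquad\dot\nu_\omega=-S\nu_\omega,\qquad\lim_{t\to T}\frac{G}{T-t}=\mathrm{Id},\qquad\nu_\omega(T)=1 .
\]
Differentiating \eqref{front} shows that, for each $p\ge1$, the point $y(t)$ and the $p$-jet of $h$ at $y(t)$ solve a closed system of ordinary differential equations.

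\section{The pump}\label{pumpsec}

\subsection{Parameters}
Let $\eps$ be a dyadic number smaller than an absolute constant, and set
\[
\gamma=\eps^6,\qquad p=10^3\eps^{-2},\qquad M=\eps^{-7}.
\]
A large number $R=R(\eps)$ is fixed in Section 4. Let $\eps_+\in\{\eps,\eps/2\}$, with corresponding numbers $\gamma_+,p_+,M_+,R_+$. For $\delta$ small in terms of all of these, put
\begin{equation}\label{par}
H=\delta^{-\gamma},\qquad\alpha=\delta^{\eps^2},\qquad\eta=\delta^{\eps},\qquad Q=\eta^{-2}.
\end{equation}
Exponents $C,C_0,C_1$ are absolute. Implicit constants may depend on $\eps$, $\eps_+$, $U^{in}$ and the number of derivatives taken. We write $A\lss B$, or $A=O_*(B)$, for $|A|\ls\alpha^{-C}B$. Thus $\log(1/\delta)\lss1$ and $H^{Cp_+}\lss1$, while $\alpha^{-C}$ is smaller than any absolute power of $1/\eta$ that occurs.

Fix pairwise nonparallel unit vectors $b_0,b_1,\dots\in\R^2$. Let $\Y(\beta,p)$ be the set of unit vectors in the directions
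\[
(1,\beta b),\qquad b\in\{0,\pm b_j,\pm2b_j:0\le j\le4p\}.
\]
We are given $\beta\in[1/H,1/100]$ and put $\Y=\Y(\beta,p)$. The pump will be a free wave whose directions lie within $\alpha^{1/2}$ of $\Y$. This whole section takes place in a frame of scale $\delta$.

For a free wave we put $f=(\nabla\theta,\partial_t\theta)$. Let $\K\Sigma$ be the solution of the Stokes system $-\Delta u+\nabla\pi=-\div\Sigma$. The kernel of $\K$ is $O(|x|^{-2})$. Therefore
\begin{equation}\label{KI}
|\K(\nabla\theta\otimes\nabla\tilde\theta)|\ls\I[f]^{1/2}\I[\tilde f]^{1/2},\qquad\I[f]=|f|^2+|x|^{-2}*|f|^2 .
\end{equation}

\subsection{Wave trains}
A \emph{burst with axis $\omega$} is a wave $\vartheta=\int A(\xi)e^{i(x\cdot\xi-t|\xi|)}d\xi$ with $|\partial^jA|\ls\alpha^{-C(1+|j|)}$, where $A$ is supported in
\[
\alpha^2\le|\xi|\le1,\qquad\alpha^2\le\angle(\xi,\omega)\le\tfrac1{10}.
\]
A \emph{train} is a wave $\theta=\Re\int\vartheta(t-s,x-s\omega)\,d\mathfrak m(s)$, where the complex measure $\mathfrak m$ has variation $\ls1$ on every unit interval.

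\begin{lemma}\label{train}
For a train, for each of its derivatives, and for $2\le q<\infty$,
\[
\|f(t)\|_q\lss\Big(\int(1+|t-s|)^{2-q}d|\mathfrak m|\Big)^{1/q},\qquad\I[f](t,x)\lss\int(1+|t-s|+|x-s\omega|)^{-15/8}d|\mathfrak m| .
\]
\end{lemma}

\begin{proof}
Stationary and nonstationary phase give $|\partial\vartheta|\lss(1+|t|+|x|)^{-1}E(t,x)$, where
\[
E=(1+||t|-|x||)^{-2}\mathbf 1_{\{\alpha^2/2\le\angle(x/t,\omega)\le1/2\}}+(1+|t|+|x|)^{-2}.
\]
Where the indicator in $E(t-s,x-s\omega)$ equals one, the function $s\mapsto|t-s|-|x-s\omega|$ has at most two monotone branches, with slope $\gtrsim\alpha^4$ in modulus. Hence $\int E(t-s,x-s\omega)\,d|\mathfrak m|\lss1$. By Jensen's inequality,
\[
|f|\lss\Big(\int(1+|t-s|+|x-s\omega|)^{-q}(1+||t-s|-|x-s\omega||)^{-2}d|\mathfrak m|\Big)^{1/q}.
\]
Integration in $x$ gives the first bound. For the second take $q=2$. The mean of $|x-x'|^{-2}$ over $|x'|=r$ is $(2r|x|)^{-1}\log\frac{r+|x|}{|r-|x||}$, so the convolution loses only a logarithm against the power $-2$.
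\end{proof}

The main part of the pump is modelled on the following wave. Here $z=x_1-t$.

\begin{lemma}\label{steady}
Let $\Omega=\alpha^3/2$. There is a burst $\vartheta^{\rm s}$ with axis $e_1$, supported in $|\xi|\ls\alpha$ and $\angle(\xi,e_1)\ls\alpha$, with the following properties. Let
\[
\theta^{\rm s}=\Re\int_\R e^{-i\Omega s}\vartheta^{\rm s}(t-s,x-se_1)\,ds,\qquad u^{\rm s}=\K(\nabla\theta^{\rm s}\otimes\nabla\theta^{\rm s}).
\]
\begin{enumerate}
\item[(i)] $\|\nabla u^{\rm s}\|_\infty\le1+\gamma_+$, $\|f^{\rm s}\|_\infty^2\le\gamma_+/4$, and $\|\nabla\theta^{\rm s}\|_\infty\gtrsim1$.
\item[(ii)] $u^{\rm s}_1$ is even and $u^{\rm s}_\perp$ is odd in $y$. At $z=y=0$ we have $\nabla u^{\rm s}=\operatorname{diag}(-1,\frac12,\frac12)+O(\alpha^{1/20})$.
\item[(iii)] On $z=0$, $u_1^{\rm s}$ is $\pi/\Omega$-periodic in $t$ with mean zero, and $|\nabla_y^2u_1^{\rm s}|\ls\alpha^{1/20}\Omega$.
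\end{enumerate}
\end{lemma}

\begin{proof}
\underline{The limiting flow.} Let $\mathcal B(y)=J_1(|y|)e^{i\arg y}$, with $J_1$ the Bessel function. Its Fourier transform is a smooth measure on the unit circle, $\mathcal B(0)=0$, and $|\mathcal B|+|\nabla\mathcal B|\ls\langle y\rangle^{-1/2}$. For $\hat\chi\in C_c^\infty(\R)$ real and even, put
\[
u^\circ=\K\big(\tfrac12\chi(z)^2|\mathcal B(y)|^2e_1\otimes e_1\big).
\]
The function $\nabla u^\circ$ is band-limited and lies in $L^{5/2}$, so it is continuous and vanishes at infinity. The multiplier producing $\partial_1u_1^\circ$ is $\xi_1^2|\xi_\perp|^2|\xi|^{-4}$, and its integral against $d\xi_1/2\pi$ is $|\xi_\perp|/4$. So, as $\chi^2$ tends to a Dirac mass, $\partial_1u^\circ_1(0)$ tends to $\frac18(|D_y||\mathcal B|^2)(0)$. This limit is negative, because $|\mathcal B|^2$ attains its minimum at $0$. By symmetry we can therefore fix $\chi$ with $\nabla u^\circ(0)=S_0\operatorname{diag}(-1,\frac12,\frac12)$ and $S_0>0$.

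Let $K_l=K^l$ for $1\le l\le L$. For each $x$, all but one of the numbers $K_l|x|$ lie outside $(K^{-1/2},K^{1/2})$. Given $L$, we can thus choose $K$ so that
\[
\Big|\sum_l(\nabla u^\circ)(K_lx)\Big|\le LS_0+C,\qquad\sum_l|\chi(K_lz)\mathcal B(K_ly)|\le C,
\]
with $C$ independent of $L$. Fix $L\gg1/\gamma_+$.

\underline{The wave.} With $N=K_l^2/\alpha+K_ls$ and $k=(\alpha N+\alpha^2/4)^{1/2}$, set
\[
\Theta(z,y)=(LS_0)^{-1/2}\sum_l\frac1{2\pi}\int\hat\chi(s)N^{-1}e^{iNz}\mathcal B(ky)\,ds .
\]
Since $(N+\alpha/2)^2=N^2+k^2$, the function $\Re(e^{-i\alpha t/2}\Theta)$ is a free wave. We have $k=K_l+O(\alpha)$, so $|\mathcal B(ky)-\mathcal B(K_ly)|\ls\alpha^{1/20}\langle y\rangle^{-9/20}$. Therefore
\[
\nabla\Theta=i(LS_0)^{-1/2}\sum_le^{iK_l^2z/\alpha}\big(\chi(K_lz)\mathcal B(K_ly)e_1+r_l\big),
\]
where $r_l$ has bounded frequencies and $\|r_l\|_5\ls\alpha^{1/20}$.

In the stress, the terms containing some $r_l$ contribute $O(\alpha^{1/20})$ to the velocity gradient. This follows from the $L^{5/2}$ boundedness of $\nabla\K$ and Bernstein's inequality. The other oscillating terms are multiples of $e_1\otimes e_1$. On such tensors the symbol of $\nabla\K$ is $O(|\xi_\perp|/|\xi|)$, which is $O(\alpha)$ here. So the velocity gradient equals $(LS_0)^{-1}\sum_l(\nabla u^\circ)(K_l\,\cdot)+O(\alpha^{1/20})$. With $\Theta(z,-y)=-\Theta(z,y)$, this proves (i) and (ii).

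The time average of the stress is $\frac12\Re(\nabla\Theta\otimes\nabla\bar\Theta)$. It is invariant under rotations in $y$. It is also invariant under the simultaneous reflection of $z$ and of $\arg y$, which conjugates $\Theta$. Hence the averaged $u_1$ vanishes on $z=0$. The time-dependent part of the velocity has $|\xi_1|\gtrsim1/\alpha$ and $|\xi_\perp|\ls1$, so it and its $y$-derivatives are $O(\alpha^{1+1/20})$.

Finally, replace the wave $\theta$ by $\alpha^{-2}\theta(\alpha^2t,\alpha^2x)$. This preserves (i) and (ii), and gives (iii). The frequencies now lie on the surface $|\xi|-\xi_1=\Omega$. Extending their density smoothly off this surface gives $\vartheta^{\rm s}$.
\end{proof}

The aberrations will be corrected by single bursts. For a burst $\vartheta$ with axis $e_1$, let $u=\K(\nabla\Re\vartheta\otimes\nabla\Re\vartheta)$ and
\[
\Phi[\vartheta](y)=\int_\R u_1(t,t,y)\,dt .
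\]

\begin{lemma}\label{span}
There are bursts $\vartheta_i^\pm$ with axis $e_1$, whose number depends only on $p_+$, with the following properties. Their frequencies satisfy $|\xi|\ge1/20$, their directions lie within $O(\alpha)$ of $\Y\setminus\{e_1\}$, and $\Phi[\vartheta_i^\pm]=\pm\Phi_i$. Every polynomial $P(y)$ of degree at most $p_+$ is the $p_+$-jet at $0$ of $\sum_ic_i(P)\Phi_i$, where $c_i$ is linear and $|c_i(P)|\le\alpha^{-C_0}|P|$.
\end{lemma}

\begin{proof}
The reflection $(t,x_1)\mapsto(-t,-x_1)$ of a real wave changes the sign of $\Phi$ and replaces the direction $(1,\beta b)$ by $(1,-\beta b)$. So it suffices to find the bursts $\vartheta_i^+$. By polarization we may use the cross term of two bursts.

Take $\xi=s(1,\beta b_j)$ and $\xi'=s'(1,2\beta b_j)$, where $s\in[\frac14,\frac12]$ and $|\xi|-\xi_1=|\xi'|-\xi_1'$. Then $s'/s=\frac14+O(\beta^2)$ does not depend on $s$. Let the two amplitudes be nonnegative bumps of radius $\alpha$ about these points, one of them multiplied by $1$ or $i$. The time integral removes the sum frequencies. It restricts the difference frequencies to the hypersurface $|\xi|-\xi_1=|\xi'|-\xi'_1$. With $\Xi=\xi-\xi'$, the symbol producing $u_1$ is a constant multiple of
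\[
(|\xi|^2-|\xi'|^2)\,|\Xi|^{-4}\,(\xi_1'\xi_\perp-\xi_1\xi'_\perp)\cdot\Xi_\perp .
\]
This has a fixed sign and size $\asymp\beta^2$. So the cross terms are the real and imaginary parts of $\int e^{ik\cdot y}d\mathfrak n(k)$. Here $\mathfrak n$ is a positive measure of mass $\gtrsim\alpha^C$, supported within $2\alpha$ of $(s-2s')\beta b_j$.

Use $p_++1$ values of $s$ and $p_++1$ values of $j$, which is possible since $p_+\le4p$. A polynomial of degree at most $p_+$ that vanishes at the resulting points vanishes on $p_++1$ lines, so it is zero. Thus the jets of the corresponding exponentials span all jets, with a right inverse of norm $\ls\beta^{-p_+}$. Since $\alpha\ll\beta^{p_+}$, the same holds after averaging against the normalized measures $\mathfrak n$.
\end{proof}

\subsection{Definition of the pump}
Let $\tau\asymp\eta^{-1/200}$ be a multiple of $\pi/\Omega$, and put $\Y_+=\Y(1/\tau,p_+)$. Let $t_j=-\tau^4-j\tau$ for $j\ge0$. Choose $-J$ among these times so that $\eta J=(R_++\frac12)\log(1/\delta)+O(1)$. The intervals $I_j=[t_{j+1},t_j]\subset[-J,-\tau^4]$ are called \emph{steps}. In each step fix equally spaced interior times $s_{ji}$, one for each index $i$ in Lemma \ref{span}.

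Let $0\le a\le1$ be smooth with $|a'|\ls\eta$. Assume that it equals $1$ on $[-J+2/\eta,-5/\eta]$ and is supported in $[-J+1/\eta,-4/\eta]$. Put
\[
\nu_+(t)=\exp\Big(-\eta\int_t^0a^2\Big).
\]
A subscript $\omega$ on a burst denotes its image under the smallest rotation taking $e_1$ to $\omega$. For parameters $c_{\omega ji}\in[-1,1]$, the \emph{pump} is
\begin{equation}\label{pump}
\begin{aligned}
\theta_0=\eta^{1/2}\Re\sum_{\omega\in\Y_+}\Big(&\int a(s)e^{-i\Omega s}\vartheta^{\rm s}_\omega(t-s,x-s\omega)\,ds\\
&+\sum_{j,i}\Big|\frac{c_{\omega ji}}\tau\Big|^{1/2}\vartheta^{\pm}_{i,\omega}(t-s_{ji},x-s_{ji}\omega)\Big),
\end{aligned}
\end{equation}
where $\pm$ is the sign of $c_{\omega ji}$. We call the two lines the \emph{main part} and the \emph{correction}. Set
\[
u_0=\K(\nabla\theta_0\otimes\nabla\theta_0),\qquad U_0=(u_0,\theta_0,\partial_t\theta_0).
\]
The amplitude $A(\xi)$ of $\theta_0$ depends continuously on $c$ and satisfies $|\partial^jA|\ls Q^{1+|j|}$. It is supported where $\alpha^2\le|\xi|\le1$ and the direction is within $\alpha^{1/2}$ of $\Y$.

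\begin{lemma}\label{pumplem}
The following bounds hold uniformly in $c$.
\begin{enumerate}
\item[(i)] $\|f_0\|_2\lss1$. For $q>3$, $\|f_0\|_q\lss\eta^{1/2}$ and $\|u_0\|_q\lss\eta$. For $t\le-2J$,
\[
\|u_0\|_\infty\lss|t|^{-15/8},\qquad\|f_0\|_{9/2}\lss\eta^{5/18}|t|^{-5/9}.
\]
\item[(ii)] On $[-2J,0]$ there is $\kappa\ge0$ with $\int\kappa\,dt=o(1)$ such that
\[
\|\nabla u_0\|_\infty\le(1+\gamma_+)\eta a^2+\kappa,\qquad\|f_0\|_\infty^2\le\tfrac12\gamma_+\eta a^2+\kappa.
\]
Moreover $\|\nabla u_0\|_\infty+\kappa\gtrsim\eta a^2$ and $\|\nabla\theta_0\|_\infty^2+\kappa\gtrsim\eta a^2$.
\item[(iii)] Let $\omega\in\Y_+$ and rotate it to $e_1$. On $|x-te_1|\le2$, with all spatial derivatives,
\[
u_0=\eta a^2u^{\rm s}+u^{\rm c}+O_*(\eta^{4/3}),\qquad\int_{-\tau^4}^0\sup_x|u_0|\,dt\lss\eta\tau^{-3/2}.
\]
Both $u^{\rm c}$ and the integrals of $u^{\rm c}(t,t,y)$ over subintervals of a step are $O_*(\eta\tau^{-1/2})$. Finally,
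\begin{equation}\label{kick}
\int_{I_j}u_1^{\rm c}(t,t,y)\,dt=\frac\eta\tau\Big(\sum_ic_{\omega ji}\Phi_i(y)+O_*(\tau^{-1/2})\Big).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from Lemma \ref{train}, \eqref{KI} and the Hardy-Littlewood-Sobolev inequality.

At time $t$, replace $a(s)$ by $a(t)$ in one main train. Since $|a(s)-a(t)|\ls\min(1,\eta|t-s|)$, the difference has $\I\lss\eta^{15/8}$. The axes of two different main trains are $\gtrsim1/(\tau\eta)$ apart on the support of $a$. So at any point all but one of them have $\I\lss\eta(\tau\eta)^{7/8}$. By \eqref{KI}, the flow of the main part equals, at each point, one rotated copy of $\eta a^2u^{\rm s}$ up to $O_*(\eta^{4/3})$.

The correction satisfies $\I\lss\eta/\tau$ and $\int\sup_x\I\,dt\lss\tau^{-2}$. Its cross term with the main part is controlled by \eqref{KI} and the Cauchy-Schwarz inequality. With Lemma \ref{steady}, this proves (ii). Let $u^{\rm c}$ be the sum of all terms of $u_0$ that contain the correction. Then $|u^{\rm c}|\lss\eta\tau^{-1/2}$. On $[-\tau^4,0]$ the main part has $\I\lss\eta^{15/8}$, and the correction has
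\[
\int_{-\tau^4}^0\sup_x\I\,dt\lss\frac\eta\tau\sum_{j\ge1}\int_0^{\tau^4}(j\tau+s)^{-15/8}ds\ls\eta\tau^{-3/2}.
\]

Now fix a step and the axis $\omega$. The self-interactions of the bursts belonging to both give the sum in \eqref{kick}, up to tails $O_*(\tau^{-7/8})$. Each such burst has $\I\lss\frac\eta\tau(1+|t-s_{ji}|)^{-15/8}$. Near this axis and during this step, all the other bursts together have $\I\lss\frac\eta\tau\tau^{-15/8}$, since the other axes are $\gtrsim\tau^3$ away. So the cross terms between bursts contribute $O_*(\frac\eta\tau\tau^{-1/2})$.

It remains to treat the cross term between the correction and the main part. Its spatial frequencies lie in a fixed annulus, so it is bounded by the product of the two supremum norms. This product is $O_*(\eta\tau^{-1/2})$ at all times. It is $O_*(\eta\tau^{-3/2})$ within a small multiple of $\tau$ of the times $t_j$. Along a line $x=x_0+t\omega$, the time frequencies of the correction are $\gtrsim\beta^2$ in modulus, and those of the main part are $O(\alpha)$. So the cross term has a primitive given by convolution with a kernel of mass $O(\beta^{-2})$ that decays rapidly on the scale $\beta^{-2}$. This gives the bounds on subintervals and on $I_j$.
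\end{proof}

\subsection{Stability of the pump}

\begin{lemma}\label{pumpstab}
$U_0$ is $(\alpha^{-C},\eta^{1/20},\nu_+)$-stable on $[-2J,0]$.
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the left side of \eqref{stab}, and $\mathcal D$ the bracket on its right. Put $\Pi=P_{\le10}$ and $N(t)=\|f_0\|_{18/5}\|P_{\le100}\nabla\phi\|_3$. Since $f_0$ has frequencies at most $1$, almost orthogonality and \eqref{prod} give, with absolute constants,
\[
\begin{gathered}
|f_0v|_{2/3}\ls\|f_0\|_\infty|v|_{2/3}+[f_0]|\Pi v|_{2/3},\\
|f_0\nabla\phi|_{-1/3}\ls\|f_0\|_\infty Y+N,\qquad|\Pi(f_0\nabla\phi)|_{-1/3}\ls N .
\end{gathered}
\]
Insert these in \eqref{en}, and use \eqref{prod} for the remaining coefficients. By Lemma \ref{pumplem}(ii),
\[
\tfrac23\|\nabla u_0\|_\infty+C\|f_0\|_\infty^2\le\dot\nu_+/\nu_++C\kappa .
\]
Also $\int[f_0]^2dt\lss1$. Gronwall's inequality gives
\[
\mathcal E\lss\mathcal D+\|N/\nu_+\|_{L^2}+\big\||\Pi v|_{2/3}/\nu_+\big\|_{L^2}.
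\]
The energy estimate for $\Pi v$ alone bounds the last term by $C(\mathcal D+\|N/\nu_+\|_{L^2}+\eta^{1/20}\mathcal E)$. Hence $\mathcal E\lss\mathcal D+\|N/\nu_+\|_{L^2}$.

Apply Lemma \ref{str} to $(\phi,\psi)/\nu_+$ on intervals of length $\ell=\frac12\eta^{-1/20}$, treating the terms containing $v$ or $\dot\nu_+$ as sources. Interpolating with $L^\infty L^2$, the norm of $P_{\le100}\nabla\phi/\nu_+$ in $L^6L^3$ on each interval is $\lss\mathcal E+\mathcal D$. Since $\|f_0\|_{L^3L^{18/5}}\lss\eta^{1/6}$,
\[
\|N/\nu_+\|_{L^2}\lss\eta^{1/6}(J/\ell)^{1/6}(\mathcal E+\mathcal D)\lss\eta^{1/120}(\mathcal E+\mathcal D).
\]
This can be absorbed.
\end{proof}

\subsection{Correction of the aberrations}

\begin{proposition}\label{lens}
Suppose that for each $c$ we are given a smooth field $u$ on $[-J,0]$, depending continuously on $c$. Suppose that $u-u_0=O_*(\eta^{1+1/24})$ in $C^{p_++2}(|x-t\omega|\le2)$ for all $\omega\in\Y_+$. Then $c$ can be chosen so that the following holds for every $\omega\in\Y_+$ and $-J\le t<0$. The backward cone of $(0,0)$ is a graph near the ray $\omega$, and on that ray
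\[
\begin{gathered}
|x(t)-t\omega|\ls\tau^{-2}|t|,\qquad|\nabla h|\le1,\qquad|\nabla^jh|\ls1+|t|^{1-j}\quad(2\le j\le p_+),\\
|G|\ls|t|,\qquad|G^{-1}|\lss|t|^{-1},\qquad\nu_\omega\asymp\nu_+ .
\end{gathered}
\]
\end{proposition}

\begin{proof}
Let $\rho(t)$ be smooth and monotone with $|\dot\rho|\ls1$, equal to $|t|$ for $|t|\le1/\eta$ and to $2/\eta$ for $t\le-4/\eta$. The target front is
\[
h^0=t+\rho-(\rho^2-|y|^2)^{1/2}.
\]
For $|t|\le1/\eta$ it is the flat cone. For $t\le-1/\eta$ and $|y|\le1$, it solves \eqref{front} with $u=0$ up to $O(\eta^2)$. Put $k=h-h^0$.

\underline{The interval $[-\tau^4,0]$.} Here the time integral of the local $C^{p_++2}$ norm of $u$ is $\iota=O_*(\eta\tau^{-3/2})$. For fixed $t\le-1$, parametrize the final directions by $\varpi/|t|$, with $|\varpi|\le1$. The ray equations give $\xi=\xi(0)+O(\iota)$ and $x=t\xi(0)+O(|t|\iota)$ in $C^{p_++1}_\varpi$. For $|t|\le1$ use the final direction itself as parameter. Since $\nabla h=-\xi_\perp/\xi_1$, the asserted bounds hold on this interval. At $t_0=-\tau^4$ the $p_+$-jet of $k$ is $O(\iota)$, and $|y(t_0)|\ls\tau^4\iota$.

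\underline{The steps.} For an arbitrary $c$, solve the jet equations backward on $I_0$. At each of the times $t_1,t_2,\dots$, keep the point $y(t_j)$, reset the jet of $k$ to zero, and continue. Let $\mathcal M_{\omega j}(c)$ be the jet of $k$ reached at $t_{j+1}$ before the reset.

Assume for the moment that $|y|\le\tau^{-1/4}$, and let $|k|$ denote the size of the jet. By \eqref{front}, for $|i|\le p_+$,
\[
\tfrac d{dt}\big(\partial^i_yk(t,y(t))\big)=\partial_y^iu_1(t,t,y(t))+O_*\big((|k|+\eta)(\rho^{-1}+|k|)+\eta^2\big).
\]
We have $\rho\ge\tau^4$. By Lemmas \ref{steady}(iii) and \ref{pumplem}(iii), $|k|\lss\eta$ on $I_j$, and
\begin{equation}\label{stepk}
\partial^i_yk(t)=\partial_y^ik(t_j)-\int_t^{t_j}\partial_y^i\big(\eta a(t_j)^2u_1^{\rm s}+u_1^{\rm c}\big)(s,s,y(t_j))\,ds+O(\eta\tau^{-2}).
\end{equation}
As $u_1^{\rm s}$ is even in $y$, this gives $\nabla^2k=O(\eta\alpha^{1/20})$ and $\nabla k=O(\eta\alpha^{1/20}|y(t_j)|+\eta\tau^{-1/3})$. Put $b=\frac12\eta a^2-1/\rho$. By Lemma \ref{steady}(ii),
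\[
\dot y=by+O(\eta\alpha^{1/20}|y|+\eta\tau^{-1/3}),\quad\nabla_yV=b\,\mathrm{Id}+O(\eta\alpha^{1/20}),\quad S=-\eta a^2+O(\eta\alpha^{1/20}).
\]
Now $b=-1/|t|$ for $|t|\le1/\eta$, and $b=0$ where $a=1$. On the remaining set, of length $O(1/\eta)$, we have $b=O(\eta)$. Also $\eta J\alpha^{1/20}\ll1$. Therefore $|G|\ls\rho$, $|G^{-1}|\ls1/\rho$, $\nu_\omega\asymp\nu_+$ and $|y|\lss\tau^{-1/3}$. The last bound justifies the assumption on $y$.

\underline{Choice of $c$.} Take $c_{\omega ji}=\alpha^{C_0}c_i(P_{\omega j})$ with $|P_{\omega j}|\le1$. The integral of $u_1^{\rm s}$ over a whole step vanishes, because $\tau$ is a multiple of its period. So \eqref{kick} and \eqref{stepk} give, uniformly,
\[
\mathcal M_{\omega j}=-\frac\eta\tau\alpha^{C_0}\big(P_{\omega j}+o(1)\big).
\]
These quantities are continuous in $P$. By Brouwer's theorem on the product of the balls $|P_{\omega j}|\le1$, they all vanish for some $P$. For this choice no reset changes anything, so the jets are those of the true cone. Since $G$ is invertible, the cone is a graph near the ray.
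\end{proof}

\section{Approximate solution in an amplifying flow}

\begin{definition}\label{amp}
A solution $U\in C([0,T];H^\infty)$ of \eqref{E}, with $T\le1$, is an \emph{$(\eps,\lambda)$-amplifier} if the following holds. There are $T_0\in(0,T)$ and a nondecreasing function $\nu$, equal to $1/\Gamma$ on $[0,T_0+\lambda]$ and to $1$ on $[T-\lambda,T]$, with $\lambda^{-R}\le\Gamma\le\lambda^{-R-1}$, such that:
\begin{enumerate}
\item[(A1)] $U(0)-U^{in}$ has frequencies at most $2/\lambda$, and $\|(u,f)(t)\|_{H^j}\le\lambda^{-2j-1}$ for $j\le M$.
\item[(A2)] For $t'\le t$,
\[
\int_{t'}^t\|\nabla u\|_\infty\le(1+\gamma)\log\frac{\nu(t)}{\nu(t')}+3\log\frac1\lambda,\qquad\int_{t'}^t\|f\|^2_\infty\le\gamma\log\frac{\nu(t)}{\nu(t')}+\log\frac1\lambda .
\]
\item[(A3)] $U$ is $(\lambda^{-3},\lambda,\nu)$-stable on $[0,T]$.
\item[(A4)] There are $X\in\R^3$ and $\beta\in[\lambda,1/100]$ with the following property. Let $T_0\le t<T$ and $r=T-t$. The backward cone of $(T,X)$ is a graph near each ray $\omega\in\Y(\beta,p)$. These rays are at least $\lambda^2r$ apart, and on each of them
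\[
\begin{gathered}
|\nabla h|\le1,\qquad|\nabla^jh|\le\lambda^{-j}r^{1-j}\quad(2\le j\le p),\\
|G|\le r/\lambda,\qquad|G^{-1}|\le1/(\lambda r),\qquad\lambda\le\nu_\omega/\nu\le1/\lambda .
\end{gathered}
\]
\end{enumerate}
\end{definition}

Let $U$ be such an amplifier, with $\lambda$ small. Let $C_1$ be a large absolute constant; it is fixed before $\eps$, and exponents $C$ do not depend on it. With $Q=\delta^{-2\eps}$ as in \eqref{par}, define the next scale $\delta$ by
\begin{equation}\label{delta}
\delta\,\Gamma=Q^{-C_1}.
\end{equation}
Finitely many powers $\lambda^{-O(1)}$ appear below, with exponents that depend on $\eps$ but not on $R$ or $R_+$. We fix $R(\eps)$ so large that all of them are at most $H$.

By \emph{scaled variables} we mean the frame of scale $\delta$ at $(T,X)$ with velocity $u(T,X)$. Let $U_0$ be a pump in this frame. Put
\[
T_1=T-Q^{C_1}\delta,\qquad T_2=T-2J\delta .
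\]

\begin{proposition}\label{seed}
For each $c$ there is a solution $U_+$ of \eqref{E} on $[0,T_2]$, depending continuously on $c$, with the following properties.
\begin{enumerate}
\item[(i)] $U_+(0)-U(0)$ has frequencies at most $Q^{C_1+1}$ and $L^2$ norm at most $\delta$.
\item[(ii)] $\dist_{[0,T_2]}(U_+,U)\le\eta^{1/20}$.
\item[(iii)] $\|\nabla^m(u_+,f_+)\|_2\ls(H^C/\delta)^m$ for every $m\ge1/\gamma$.
\item[(iv)] In scaled variables, $U_+-U-U_0$ has $Y\le\eta^{3/5}$ at time $-2J$.
\end{enumerate}
\end{proposition}

The rest of this section is the proof. A function is \emph{negligible} if its $H^3$ norm is $O(\delta^{10})$.

\subsection{The background}
Apply Lemma \ref{growth} with $n_0=\lambda^{-30}$ and $(u^1,f^1)=P_{\le n_0}(u,f)$. By (A1) and (A2), for every $m\ge1/\gamma$,
\begin{equation}\label{bghigh}
\|\nabla^m(u,f)\|_2\ls(H^C\Gamma)^m .
\end{equation}
Write $(\bar u,\bar f)$ for $(u,f)$ in scaled variables. We use (A1) for fewer than $M/2$ derivatives, and \eqref{delta} with \eqref{bghigh} for more. For $|t|\le Q^{C_1}$ and all $j\ge0$ this gives
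\begin{equation}\label{bg}
\begin{gathered}
|\bar u|\ls\delta^{1/2}(|t|+|x|),\qquad[\bar u]\ls H,\qquad[\nabla^{j+1}\bar u]\ls\delta^{1/2},\\
[\nabla^j\bar f]+\|\nabla^j\bar f\|_9+\|\nabla^{j+1}\bar f\|_{9/2}\ls\delta^{1/7}.
\end{gathered}
\end{equation}
Consequently, in scaled variables and for $|t|\le Q^{C_1}$, the residual of $U+U_0$ is
\begin{equation}\label{res0}
(F_1,F_2,F_3)=(u_0\cdot\nabla\theta_0,\ u_0\cdot\nabla w_0,\ 0)+(r_1,r_2,\div r_3).
\end{equation}
Here $r_1,r_2,r_3$ and their derivatives are $O(\delta^{1/8})$ in $L^2$, and $|r_2|_{-1/3}+|r_3|_{-1/3}\ls\delta^{1/8}$.

Only the term $\delta\partial_tu_0$ needs comment. The Fourier transform of $\partial_t(\nabla\theta_0\otimes\nabla\theta_0)$ is $O_*(|\xi|)$, since $||\xi'|-|\xi''||\le|\xi'-\xi''|$ and all sum frequencies exceed $\alpha^2$. So $\partial_tu_0$ is the divergence of a band-limited tensor whose transform is $O_*(|\xi|^{-1})$.

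\subsection{Geometric optics}
We work in the original variables on $[T_0,T_1]$, and solve the linearized system, that is, \eqref{L} with $\tilde U=U$.

Fix $\omega\in\Y$ and replace $h$ by its Taylor polynomial of degree $p$ at $y(t)$. Since the jet equations are closed, the error in \eqref{front} vanishes to order $p+1$ at $y(t)$. On the tube $|y-y(t)|\le\alpha^{1/3}r$ it is $O(H\alpha^{p/3})=O(\delta^{300})$. It can therefore be ignored, together with the few derivatives of it that occur. Put
\[
\mu=\delta/\nu_\omega,\qquad z=x_1-h(t,y),\qquad\zeta=z/\mu,\qquad\varpi=G^{-1}(y-y(t)).
\]
By \eqref{delta} and the properties of $\nu$, we have $\delta/H\le\mu\le H^2Q^{-C_1}r$.

A \emph{pulse of size $A(t)$} is a function $g(t,\varpi,\zeta)$ supported in $|\varpi|\le\alpha^{2/5}$, with $\zeta$-frequencies of modulus between $\alpha^3$ and $3$, such that
\[
|\zeta^l(r\partial_t)^i\partial_\varpi^jg|\ls Q^{l+2i+2|j|}A(t).
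\]
We need this for all $l$ and for $i+|j|\le C/\gamma$. The calculation takes $O(1/\eps)$ steps, each using boundedly many derivatives, so (A1) supplies enough regularity.

We expand the coefficients of the system in $z$ to order $C/\eps$; the remainders are negligible. On pulses, $z$ and $\partial_z^{-1}$ multiply the size by $Q^C\mu$. Also $\nabla=\n\partial_z$ and $D_t=-|\n|\partial_z$, up to \emph{slow} operators which multiply the size by $Q^C/r$. Replacing $\partial_z$ by a slow operator thus gains a factor $Q^C\mu/r\le Q^{-C_1/2}$. Terms with such a gain are called \emph{lower order}.

\underline{The fluid equation.} Let $P_\n$ be the orthogonal projection onto $\n^\perp$. For a vector pulse $F$, the field $-|\n|^{-2}P_\n\partial_z^{-2}F$ agrees to leading order with the curl of a pulse. With a suitable pressure, this curl $v$ solves
\[
\partial_tv+u\cdot\nabla v+v\cdot\nabla u-\Delta v+\nabla\pi=F
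\]
up to a lower order pulse. We repeat this $C/\eps$ times. To every scalar pulse $\phi$ we thus associate a divergence free pulse
\[
v=(P_\n\nabla\theta)\phi+\text{lower order}
\]
which solves the third equation of \eqref{L} up to a negligible error.

\underline{The wave equation.} Put $\psi=D_t\phi+v\cdot\nabla\theta$. In the coordinates $(t,z,y)$,
\[
\begin{aligned}
D_t&=\partial_t+u_\perp\cdot\nabla_y+(-|\n|+Sz+O(z^2))\partial_z,\\
\Delta&=|\n|^2\partial_z^2-2\nabla h\cdot\nabla_y\partial_z-(\Delta h)\partial_z+\Delta_y .
\end{aligned}
\]
Use $\div_yV=-S-\div(\nabla h/|\n|)$. Up to lower order terms we obtain
\[
D_t\psi+v\cdot\nabla w-\Delta\phi=-2|\n|\,\mathcal T\partial_z\phi,
\]
where
\[
\mathcal T=\partial_t+V\cdot\nabla_y+Sz\partial_z+S+\tfrac12\div_yV+\tfrac12(\partial_t+V\cdot\nabla_y)\log|\n|+\tfrac12|P_\n\nabla\theta|^2 .
\]
In the variables $(\varpi,\zeta)$, the vector field in $\mathcal T$ is
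\[
\partial_t+O(H^C|\varpi|^2/r)\nabla_\varpi+O(H^C|\varpi|)\zeta\partial_\zeta .
\]
Its flow changes supports in $\varpi$ and frequencies in $\zeta$ by factors $1+o(1)$. The zeroth order coefficient differs from its value on the ray by $O(H^C|\varpi|/r)$, whose time integral is small. On the ray, solutions of $\mathcal Tg=0$ are proportional to
\[
\nu_\omega\,(|\n|\det G)^{-1/2}\exp\Big(-\tfrac12\int|P_\n\nabla\theta|^2\Big).
\]
By (A2) and (A4) this is $\nu_\omega/r$ up to factors $H^{\pm C}$. So let
\[
A_0(t)=\frac{\delta^{3/2}}{\mu r}.
\]
When $\mathcal Tg=F$ is solved backward, final data of size $A_0$ and a source of size $A_0/r$ give a pulse of size $Q^CA_0$.

\underline{The final data.} In scaled variables at $t=-Q^{C_1}$, stationary phase in the direction of $\xi$ gives
\[
\theta_0=|t|^{-1}\sum_{\omega\in\Y}\mathcal R_\omega(y/|t|,z)+O(Q^C|t|^{-2}).
\]
Here each term is written in its own rotated coordinates, and $z$ is measured from the flat cone. The error and its derivatives decay rapidly away from a shell of thickness $Q^C$. The profile $\mathcal R_\omega$ is supported where $|y|/|t|\ls\alpha^{1/2}$, and its $z$-frequencies have modulus in $[\alpha^2/2,1]$.

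In the original variables, at time $T_1$, the polynomial $h$ differs on the tube from the flat cone moving with velocity $u(T,X)$ by $O(Hr^2)$. This is much smaller than $\delta^{3/2}$. So each $\mathcal R_\omega$ provides final data of size $Q^CA_0$ for $\partial_z\phi$.

Solve $\mathcal T\partial_z\phi=0$ backward with these data. Then remove the lower order terms successively, $C/\eps$ times, with zero final data. All terms are supported in the flow-out of the original support, both in $\varpi$ and in $\zeta$-frequency. Summing over $\omega$ gives $W=(v_W,\phi_W,\psi_W)$, which is linear in $\theta_0$ and solves the linearized system up to a negligible error. The pulses $\nabla\phi_W$, $\psi_W$ and $\nabla v_W$ have size $Q^CA_0$, and they occupy a volume $Q^Cr^2\mu$. By \eqref{prod}, in scaled variables at $t=-Q^{C_1}$,
\begin{equation}\label{match}
Y(W-U_0)\ls Q^C|t|^{-7/9}.
\end{equation}

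\subsection{Continuation to the initial time}
Let $\chi(t)$ increase from $0$ to $1$ on $[T_0,T_0+\lambda]$. Up to a negligible term, the linearized residual of $\chi W$ is $\chi'W$. We remove it by a backward parametrix on $[0,T_0+\lambda]$.

In the linearized system, replace $\Delta\phi$ by $(\Delta-n_1^2)\phi$, and replace the fluid equation by
\[
(n_1^2-\Delta)v+\nabla\pi=-\div(\nabla\theta\otimes\nabla\phi+\nabla\phi\otimes\nabla\theta)+F_3 .
\]
Now $v$ is given by an operator of order zero acting on $\phi$, plus a source. The modified system is hyperbolic, and we solve it backward from zero final data.

Use the Sobolev norms defined by $(n_1^2-\Delta)^{j/2}$, with $|j|\le C/\gamma$. Take $n_1=\lambda^{-O(1)}$ so large that the terms with further derivatives of the coefficients contribute $O(1)$ to the growth rate. That rate is then $\ls\|\nabla u\|_\infty+\|f\|_\infty^2+1$. Since $\nu$ is constant on this interval, (A2) bounds the propagator by $\lambda^{-O(1)}$.

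The resulting function solves the true linearized system up to a new residual $\hat F$. Up to signs, its components are $0$, $n_1^2\phi$ and $\partial_tv+u\cdot\nabla v+v\cdot\nabla u-n_1^2v$. Set
\[
|F|_{j,i}=\max_{l\le i}\sup_t\|\partial_t^lF\|_{H^{j+1-l}\times H^{j-l}\times H^{j-1-l}}.
\]
Then $|\hat F|_{j+1,i}\le H|F|_{j,i+1}$, so each application gains one derivative. On the other hand, $\partial_1^{-1}=\partial_z^{-1}$ acts on pulses. Hence, for $j\ge0$,
\[
|\chi'W|_{j-i,i}\ls Q^C\delta^{3/2}(H^CQ^{C_1})^{j+1}Q^{-iC_1/2}.
\]
After $C/\eps$ applications the residual is negligible. We obtain a corrector $Z$, vanishing for $t\ge T_0+\lambda$, such that $\chi W+Z$ has negligible linearized residual on $[0,T_1]$, and
\begin{equation}\label{Z}
\|Z\|_{H^j}\ls Q^C\delta^{3/2}(H^CQ^{C_1})^{j+1},\qquad0\le j\le100/\gamma .
\end{equation}

Define $U_+(0)$ to be $U(0)$ plus the truncation of $Z(0)$ at frequency $H^{C+1}Q^{C_1}$. By \eqref{Z}, the part removed is negligible and (i) holds.

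\subsection{The exact solution}
Let $\tilde U=U+\chi W+Z$ on $[0,T_1]$, and $\tilde U=U+U_0$ on $(T_1,T_2]$. The pulse bounds give
\[
[(\nabla\phi_W,\psi_W)]\ls Q^C\delta^{1/18}r^{-5/9},\qquad\|\nabla v_W\|_\infty\ls Q^C\delta^{1/2}r^{-1}.
\]
With \eqref{Z} and Lemma \ref{pumplem}(i), they imply $\dist_{[0,T_2]}(\tilde U,U)\le\eta^{1/4}$.

On $[0,T_1]$ the residual of $\tilde U$ is quadratic in $\chi W+Z$, up to negligible terms. Products of pulses on different rays are negligible by (A4). Products containing $Z$ are $O(\delta^3Q^{CC_1})$.

For a single pulse there are two cancellations. First, the leading parts of $\Delta\phi\nabla\phi$ and $\frac12\nabla|\nabla\phi|^2$ coincide. Modulo a gradient, the force therefore has size $Q^CA_0^2/r$. By \eqref{prod} and $1/\nu\le H\mu/\delta$,
\[
\frac{|F_3|_{-4/3}}\nu\ls Q^C\frac\mu\delta\,\frac{A_0^2}r\,(r^2\mu)^{17/18}\ls Q^C\delta^{35/18}r^{-10/9}.
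\]
Second, $v_W\cdot\n$ is of lower order, because $\div v_W=0$. Thus $v_W\cdot\nabla$ multiplies sizes by $Q^C\mu A_0/r$, and
\[
\frac{\|F_1\|_{H^1}+\|F_2\|_2}\nu\ls Q^C\frac\mu\delta\,\frac{\mu A_0^2}r\,(r^2\mu)^{1/2}\ls Q^C\delta^2r^{-3/2}.
\]

Assume, as a bootstrap hypothesis, that $U_+$ exists on an initial interval and stays within distance $\eta^{1/15}$ of $\tilde U$. Then (A3) applies, since $\eta^{1/20}\ll\lambda$. Let $\mathcal E(t)$ be $Y(t)$ for the difference $U_+-\tilde U$, plus the $L^2$ norm of $|v|_{2/3}$ up to time $t$. On $[0,T_1]$ we get $\mathcal E\ls Q^C\delta^{35/18}r^{-11/18}$. In scaled variables this reads
\[
\mathcal E(t)\ls Q^C|t|^{-11/18},\qquad t\le-Q^{C_1}.
\]
Next use \eqref{match}, \eqref{res0} and Lemma \ref{pumplem}(i). For $-Q^{C_1}\le t\le-2J$ they give
\[
\mathcal E(t)\ls Q^{C-11C_1/18}+\alpha^{-C}|t|^{-7/8}+\delta^{1/9}.
\]
Since $11/18>3/5$ and $C_1$ is large, in both ranges
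\begin{equation}\label{err}
\mathcal E(t)\le|t|^{-3/5}.
\end{equation}

Apply Lemma \ref{growth} to $U_+$, with the same $(u^1,f^1)$ as in \eqref{bghigh}. Now $N_m(0)\ls H^CQ^{C_1}$, so $N_m\ls H^CQ^{C_1}\Gamma=H^C/\delta$. This is (iii). In scaled variables, the parts of $U_+$ and $\tilde U$ above a frequency $H^C$ are therefore negligible. Bernstein's inequality and \eqref{err}, summed over dyadic ranges of $|t|$, give
\[
\dist(U_+,\tilde U)\ls H^C\sum_{2^j\ge J}2^{j/2}2^{-3j/5}\ls H^C\eta^{1/10}.
\]
This improves the bootstrap hypothesis. Hence $U_+$ exists on $[0,T_2]$, and (ii) and (iv) follow. Proposition \ref{seed} is proved.

\section{Uniform estimates while the pump acts}

\begin{proposition}\label{step}
There is $\lambda_*(\eps)>0$ with the following property. Let $U$ be an $(\eps,\lambda)$-amplifier on $[0,T]$ with $\lambda\le\lambda_*(\eps)$, and let $\eps_+\in\{\eps,\eps/2\}$. Then, for some $c$, the solution $U_+$ of Proposition \ref{seed} extends to an $(\eps_+,\delta)$-amplifier on the same interval $[0,T]$. Moreover
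\begin{equation}\label{low}
\int_{T_2}^{T-\delta}\|\nabla u_+\|_\infty\,dt\ge4,\qquad\int_{T_2}^{T-\delta}\|\nabla\theta_+\|_\infty^2\,dt\ge4 .
\end{equation}
\end{proposition}

\begin{proof}
We use scaled variables on $[-2J,0]$, where $J\lss1/\eta$. The new flow can magnify errors by $\delta^{-R_+-1}$. So we first construct an approximate solution whose accuracy is an arbitrary power of $\delta$.

\underline{Iteration.} We look for it in the form $U+U_0+D$, with $D=(v,\phi,\psi)$ and $g=(\nabla\phi,\psi)$. As data at $-2J$, take $U_+-U-U_0$ truncated at a frequency $n=H^C$. By Proposition \ref{seed}(iii) and \eqref{bghigh}, the part removed is $O(\delta^N)$ for every $N$. Set
\[
\|g\|_\X=\|g\|_{L^\infty L^2}+\|g\|_{L^4L^4},\qquad\|v\|_\V=\delta^{1/2}\sup_t|v|_{-1/3}+\big\||v|_{2/3}\big\|_{L^2}.
\]
We perform Picard iteration, starting from $D=0$. On the left we keep the wave system transported by $\bar u$, and the operator $\delta\partial_t-\Delta$. All other terms are treated as sources.

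Every bound below holds simultaneously for all derivatives $(\nabla/n)^j$, with constants depending on $j$ and on the number of the iterate. The loss of a bounded number of derivatives thus costs $n^C\lss1$. By \eqref{bg}, the energy estimate and Lemma \ref{str} apply on the whole interval. We use that lemma at frequency $nH$; the part above $nH$ is controlled by the higher derivatives. This gives
\[
\|g\|_\X\lss\|g(-2J)\|_2+\|(\nabla F_1,F_2)\|_{L^1L^2},\qquad\|v\|_\V\ls Y(-2J)+\big\||\Sigma|_{-1/3}\big\|_{L^2},
\]
where $\div\Sigma$ is the source in the fluid equation. By Lemma \ref{pumplem}(i), H\"older's inequality and $\|v\|_{18/5}\ls|v|_{2/3}$,
\begin{align*}
\|u_0f_0\|_{L^1L^2}&\lss\eta^{1/2},\\
\|u_0g\|_{L^1L^2}&\le\|u_0\|_{L^{4/3}L^4}\|g\|_{L^4L^4}\lss\eta^{1/4}\|g\|_\X,\\
\|v(f_0+g)\|_{L^1L^2}&\ls\|v\|_\V\|f_0+g\|_{L^2L^{9/2}}\lss(1+\eta^{-1/4}\|g\|_\X)\|v\|_\V,\\
\|(f_0+g)g\|_{L^2L^{18/11}}&\le\|f_0+g\|_{L^3L^{18/5}}\|g\|_{L^6L^3}\lss(\eta^{1/6}+\eta^{-1/9}\|g\|_\X)\|g\|_\X .
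\end{align*}
Each remaining term carries a fixed positive power of $\delta$, by \eqref{bg}, \eqref{res0} and \eqref{prod}. For example, $\delta v\otimes v$ contributes $O_*(\delta^{1/2}\|v\|_\V^2)$. Hence the iterates satisfy
\begin{equation}\label{pic}
\|g\|_\X+\eta^{-1/12}\|v\|_\V\lss\eta^{1/2},
\end{equation}
and successive differences gain a factor $O_*(\eta^{1/12})$ in this norm. For any $N$, finitely many iterations give $U^{\rm ap}=U+U_0+D$ whose residual is $O(\delta^N)$ in the norms of \eqref{stab}. By \eqref{bg} and \eqref{pic},
\begin{equation}\label{close}
\dist_{[-2J,0]}(U^{\rm ap},U_0)\lss\eta^{1/12}.
\end{equation}

\underline{The velocity error.} In the energy identity for $g$, the source $u_0f_0$ contributes at most
\[
\|u_0f_0\|_{L^{12/11}L^{12/7}}\|g\|_{L^{12}L^{12/5}}\lss\eta^{3/2-11/12}\,\eta^{1/2}=\eta^{1+1/12}.
\]
The data and the other sources obey the same bound. So $\|g\|_{L^\infty L^2}\lss\eta^{1/2+1/24}$.

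It follows that $\Sigma$ is $O_*(\eta^{1+1/24})$ in $L^2\cap L^\infty$, uniformly in time. Here we used that $\delta v\otimes v=O_*(\eta^{7/6})$ by \eqref{pic}. Let $\mathbb P$ be the Leray projection. Then
\[
\|e^{s\Delta}\mathbb P\div\Sigma\|_\infty\ls\min\big(s^{-1/2}\|\Sigma\|_\infty,\ s^{-5/4}\|\Sigma\|_2\big),
\]
which is integrable in $s$. For $t\ge-J$, the data of $v$ contribute $O(\delta^{5/12})$ by the smoothing of the heat flow. Duhamel's formula and $n^{p_++2}\lss1$ now give
\begin{equation}\label{noise}
\|v(t)\|_{C^{p_++2}}\lss\eta^{1+1/24},\qquad-J\le t\le0 .
\end{equation}

\underline{The exact solution.} Suppose that $\dist(U_+,U^{\rm ap})\le\eta$ on an interval starting at $-2J$. By \eqref{close} and Lemma \ref{pumpstab}, the difference has $Y\ls\delta^{N-R_+-2}$. Lemma \ref{growth} with $(u^1,f^1)=0$ bounds $(u_+,f_+)$ in $H^{2M_++10}$ by a power of $1/\delta$ that does not depend on $N$. For $N$ large, interpolation makes the difference $O(\delta^{10})$ in $H^{M_++3}$. This closes the bootstrap. So $U_+$ exists up to $T$, for every $c$, and depends continuously on $c$.

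By \eqref{bg} and \eqref{noise}, the velocity $u_+$ satisfies the hypothesis of Proposition \ref{lens}. We fix $c$ as in that proposition.

\underline{Verification of Definition \ref{amp}.} Take $T-J\delta$ as the new $T_0$. Take $\nu_+$, extended as a constant to the left, as the new $\nu$. The choice of $J$ gives $\delta^{-R_+}\le\Gamma_+\le\delta^{-R_+-1}$.

Property (A1) follows from Proposition \ref{seed}(i) and (iii) on $[0,T_2]$, and from \eqref{pic} afterwards.

For (A2), Proposition \ref{seed}(ii) and $\Gamma\le1/\delta$ bound the two integrals over $[0,T_2]$ by $2\log(1/\delta)$ and $\frac12\log(1/\delta)$. On $[T_2,T]$ use Lemma \ref{pumplem}(ii) and \eqref{close}. The lower bounds in that lemma give \eqref{low}, since $\eta\int a^2\to\infty$ as $\delta\to0$.

For (A3), a triple within distance $\delta$ of $U_+$ is within distance $\lambda$ of $U$ on $[0,T_2]$. There $\nu_+$ is constant, so \eqref{stab} holds with $B=\lambda^{-3}\Gamma\le1/\delta$. On $[T_2,T]$ it holds with $B=\alpha^{-C}$, by Lemma \ref{pumpstab}. Concatenation gives $B\le\delta^{-3}$.

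Finally, (A4) holds with the same point $X$ and the angle $1/\tau$, by rescaling Proposition \ref{lens}.
\end{proof}

\section{The proof of Theorem \ref{main}}

\subsection{The first amplifier}
Fix $\eps_1$ small in terms of $1-\sigma$. Let $U$ be the local solution with data $U^{in}$. Take $\eps=\eps_+=\eps_1$ and $\beta=1/100$. Let $\delta=\lambda_1$ be very small, and set $T=2J\delta$ and $X=0$, so that $T_2=0$. Prescribe the data $U^{in}+U_0$ at time zero.

The bounds \eqref{bg} hold on $[-2J,0]$, because $U$ is a fixed smooth solution. The proof of Proposition \ref{step} therefore applies, with zero data for $D$ and with nothing to check before $T_2$. It gives an $(\eps_1,\lambda_1)$-amplifier $U_1$ on $[0,T]$.

By Lemma \ref{pumplem}(i) and scaling, the distance from $U_1(0)$ to $U^{in}$ in the norm of Theorem \ref{main} is $O(\alpha^{-C}\delta^{1-\sigma})$. Both this distance and $T$ tend to zero with $\lambda_1$.

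\subsection{Iteration}
Given an $(\eps_k,\lambda_k)$-amplifier $U_k$, let $\lambda_{k+1}$ be the number $\delta$ defined by \eqref{delta}. Then $\lambda_{k+1}\le\lambda_k^2$. Put $\eps_{k+1}=\eps_k/2$ if $\lambda_{k+1}\le\lambda_*(\eps_k/2)$, and $\eps_{k+1}=\eps_k$ otherwise. Proposition \ref{step} gives an $(\eps_{k+1},\lambda_{k+1})$-amplifier $U_{k+1}$ on $[0,T]$. The condition $\lambda_k\le\lambda_*(\eps_k)$ persists. Since $\lambda_k\to0$, we have $\eps_k\to0$.

By Proposition \ref{seed}(i),
\[
\|U_{k+1}(0)-U_k(0)\|_{H^s}\le\lambda_{k+1}^{1/2}\qquad\text{for }s\le\eps_k^{-1/2}.
\]
Thus the data converge in every $H^s$. If $\lambda_1$ is small, their limit is within $\epsilon_0$ of $U^{in}$ in the required norm.

\subsection{The limit}
Let $T_{2,k}$ be the time $T_2$ used in constructing $U_k$. Then
\[
T_{2,k}<T-\lambda_k<T_{2,k+1},\qquad T_{2,k}\to T.
\]
By Proposition \ref{seed}(ii), the distance from $U_{k+1}$ to $U_k$ on $[0,T_{2,k+1}]$ is at most $\lambda_k$. Hence
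\begin{equation}\label{sum}
\dist_{[0,T-\lambda_k]}(U_l,U_k)\le1\qquad\text{for all }l\ge k .
\end{equation}
On every compact subinterval of $[0,T)$, the integrals $\int(\|\nabla u_l\|_\infty+\|f_l\|_\infty^2)\,dt$ are therefore bounded uniformly in $l$. Lemma \ref{growth} gives uniform bounds in every $H^m$ there. So $U_l$ converges to the solution $U\in C([0,T);H^\infty)$ with the limiting data.

By \eqref{low} and \eqref{sum}, each of the disjoint intervals $[T_{2,k},T-\lambda_k]$ contributes at least $1$ to $\int\|\nabla u\|_\infty\,dt$ and at least $1$ to $\int\|\nabla\theta\|_\infty^2\,dt$. Both integrals over $[0,T)$ are infinite. Since $|\nabla d|=|\nabla\theta|$, Theorem \ref{main} is proved.\qed

\end{document}
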